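\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rb}{\bar{r}}
\newcommand{\zb}{\bar{z}}
\newcommand{\xib}{\bar{\xi}}
\newcommand{\phib}{\bar{\phi}}
\newcommand{\ub}{\bar{u}}

\title{Optimal vorticity growth for axisymmetric, swirl-free solutions of the Euler equation in four and five dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the fastest possible growth of the vorticity for smooth, axisymmetric, swirl-free solutions of the Euler equation in four and five dimensions: it is exponential. The upper bound holds for all such data in $H^s(\R^4)$, $s>3$, and in $H^s(\R^5)$, $s>4$, with no further hypothesis. It is attained, for all time, by a solution with smooth, compactly supported vorticity. In particular, the exponential growth allowed by a recent theorem of Miller does occur. Under a mild integrability condition we also obtain a double exponential bound in six dimensions, and we show in every dimension that the vorticity cannot blow up at a bounded distance from the axis. The growing solution is a perturbation of an energy-maximizing vortex, and the main step is to prove that this vortex has a hyperbolic stagnation point on the axis.
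\end{abstract}

\section{Introduction}

The velocity $u$ and the pressure $p$ of an ideal incompressible fluid in $\R^d$ satisfy the Euler equation
\begin{equation}
\partial_t u+(u\cdot\nabla)u+\nabla p=0,\qquad \nabla\cdot u=0.
\end{equation}
Let $d\geq 3$, and write $x=(x',z)\in\R^{d-1}\times\R$, $r=|x'|$ and $e_r=(x'/r,0)$. A vector field is called axisymmetric and swirl-free if it has the form $u=u_r(r,z)e_r+u_z(r,z)e_z$. The equation preserves this form, and the vorticity then reduces to the scalar $\omega=\partial_z u_r-\partial_r u_z$. (This is the negative of the scalar used in \cite{Miller}.) Throughout the paper we set
\begin{equation}
m=d-2,\qquad \xi=\frac{\omega}{r^m}.
\end{equation}
The relative vorticity $\xi$ is transported,
\begin{equation}\label{Transport}
(\partial_t+u\cdot\nabla)\xi=0,
\end{equation}
so the vorticity of a particle grows exactly when the particle moves away from the axis.

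A smooth vorticity typically vanishes only to first order on the axis. When $d=3$ this is enough to make $\xi$ bounded, and smooth solutions are global \cite{UY}. When $d\geq4$ it gives $\xi\sim r^{1-m}$, so a particle that starts close to the axis can be amplified by an arbitrarily large factor. Our first two theorems identify how fast this can happen when $d=4$ or $d=5$.

\begin{theorem}\label{UpperThm}
Let $u^0\in H^s_{df}(\R^d)$ be axisymmetric and swirl-free, where either $d=4$ and $s>3$, or $d=5$ and $s>4$. Then the solution of the Euler equation is global, $u\in C([0,+\infty);H^s_{df}(\R^d))$, and there is a constant $C_0$, depending on $u^0$, such that for all $t\geq0$,
\begin{equation}
\|\omega(\cdot,t)\|_{L^\infty}\leq C_0e^{C_0t}.
\end{equation}
\end{theorem}

\begin{theorem}\label{LowerThm}
Let $d=4$ or $d=5$. There exist a constant $c_0>0$ and an axisymmetric, swirl-free $u^0\in\bigcap_{s\geq0}H^s_{df}(\R^d)$, with compactly supported vorticity $\omega^0\geq0$, such that for all $t\geq0$,
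\begin{equation}
\|\omega(\cdot,t)\|_{L^\infty}\geq c_0e^{c_0t}.
\end{equation}
When $d=3$, the same is true with $u^0\in H^s_{df}(\R^3)$, for any prescribed $\frac52<s<3$.
\end{theorem}

Theorem \ref{UpperThm} is a special case of a result valid in every dimension.

\begin{theorem}\label{GeneralThm}
Let $d\geq3$ and $s>1+\frac d2$. Let $u^0\in H^s_{df}(\R^d)$ be axisymmetric and swirl-free, with
\begin{equation}\label{Hyp}
\xi^0\in L^q(\R^d)+L^\infty(\R^d)\quad\text{for some }\ \frac{d}{d-2}<q<+\infty,
\end{equation}
and set $K=\|u^0\|_{L^2}+\|\xi^0\|_{L^q+L^\infty}$. There are constants $C=C(d,q)$ and $C_0=C_0(d,q,u^0)$ such that for all $0\leq t<T_{max}$,
\begin{equation}\label{LocalBound}
|\omega(r,z,t)|\leq C_0e^{CKt}(1+r)^{d-2}.
\end{equation}
Furthermore, the following statements hold.
\begin{enumerate}
\item[(a)] If $d\leq5$, then $T_{max}=+\infty$ and $\|\omega(\cdot,t)\|_{L^\infty}\leq C_0e^{CKt}$.
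\item[(b)] If $d=6$, then $T_{max}=+\infty$ and $\|\omega(\cdot,t)\|_{L^\infty}\leq \exp\left(C_0e^{CKt}\right)$.
\item[(c)] If $\omega^0\geq0$ is compactly supported, then the conclusion of (a) holds in every dimension.
\item[(d)] If $d\geq7$, $\omega^0$ is compactly supported, and $T_{max}<+\infty$, then the largest distance $R(t)$ from the axis to a point of the support of $\omega(\cdot,t)$ satisfies $2+R(t)\geq c_0(T_{max}-t)^{-\frac{4}{d-6}}$ for some $c_0>0$.
\end{enumerate}
\end{theorem}

Condition \eqref{Hyp} is satisfied by all Schwartz class data, and by all smooth data with compactly supported vorticity; see Proposition \ref{HypProp}.

\begin{remark}
Miller \cite{Miller} proved the exponential upper bound for $d=4$, assuming $s>4$ and $\xi^0\in L^{2,1}(\R^4)$. Theorem \ref{UpperThm} removes the Lorentz space hypothesis, lowers $s$ to the threshold of the local theory, and adds the case $d=5$. The four dimensional data in Theorem \ref{LowerThm} satisfy Miller's hypotheses, so his exponential cannot be replaced by any subexponential function of time.

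The results preceding \cite{Miller} assumed $\xi^0\in L^\infty$ \cite{CJL,MillerTsai,Lim,LimJeong}. Under that assumption, and for compactly supported vorticity, Lim and Jeong \cite{LimJeong} showed that growth is at most polynomial when $d\leq5$. Theorem \ref{LowerThm} shows that this fails for general smooth data. Part (c) of Theorem \ref{GeneralThm} extends the global regularity theorem of Lim \cite{Lim} for single-signed vorticity to unbounded $\xi^0$. In three dimensions, Egamberganov \cite{Egamberganov} asked whether the exponential bound of Danchin \cite{Danchin} for $\xi^0\in L^{3,1}$ is attained. Our three dimensional data belong to Danchin's class, so the answer is yes.
\end{remark}

\begin{remark}
Global regularity for $4\leq d\leq6$ with unbounded $\xi^0$, and in a cylinder for all $d$, is due to Shao, Wei, and Zhang \cite{SWZ}. They work in the critical space $L^{\frac{d}{d-2},\infty}$, which permits a slightly stronger singularity than \eqref{Hyp} but imposes decay at infinity. Their bound for $d=4$ is a triple exponential; see the account in \cite[Remark 1.5]{Miller}. What is new in our upper bounds is therefore the rates, and the absence of a decay hypothesis in Theorem \ref{UpperThm}.

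The device of truncating $r$ at a small radius, used in Proposition \ref{StretchProp}, comes from \cite{SWZ}. Our observation is that, for subcritical $q$, this radius need only be exponentially small. The use of the energy far from the axis follows \cite{LimJeong}. The exponent $\frac{d}{d-2}$ corresponds to $\omega^0\sim r^{1-2/d}$, and below this H\"older regularity solutions can blow up in finite time \cite{Elgindi,SWZZ}.
\end{remark}

\begin{remark}
The proof of Theorem \ref{LowerThm} uses a travelling vortex that maximizes the energy at fixed impulse. For $d=3$ this is Hill's vortex, and both the variational approach and the resulting stability are well known \cite{FT,Wan,Choi}. Choi and Jeong \cite{ChoiJeong} combined this stability with the flow near Hill's vortex to prove filamentation, and we adopt the same general strategy.

For $d\geq4$ we know no formula for the maximizers, and they could a priori be rings that outrun all of the fluid on the axis. Theorem \ref{TouchThm} excludes this for $d\leq5$. Each maximizer then has a hyperbolic stagnation point on the axis, which keeps lifting particles with ever larger values of $\xi$.
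\end{remark}

\begin{remark}
We do not settle whether smooth solutions can blow up when $d\geq7$, a question raised in \cite{DrivasElgindi}, nor whether the double exponential in (b) is attained. By (d), blowup from compactly supported vorticity would require the vorticity to reach $r=+\infty$ in finite time. The rate in (d) is the one obtained by formally extending Childress's eroding dipole \cite{Childress} to dimension $d$. A three dimensional vortex patch of this kind was recently constructed by del Pino, Juneman, Musso, and Wei \cite{DJMW}.
\end{remark}

\subsection{Definitions}

The space $H^s_{df}(\R^d)$ consists of the divergence free vector fields in $H^s(\R^d;\R^d)$. We identify axisymmetric functions on $\R^d$ with functions on the half-plane $\Pi=\{(r,z):r\geq0\}$, and Lebesgue norms are always taken in $\R^d$. The norm of $L^q+L^\infty$ is
\begin{equation}
\|f\|_{L^q+L^\infty}=\inf\left\{\|f_1\|_{L^q}+\|f_2\|_{L^\infty}:f=f_1+f_2\right\}.
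\end{equation}
It is invariant under volume preserving maps, and it controls the $L^q$ norm on balls of radius $2$. We write $q'$ for the conjugate exponent of $q$.

Constants denoted by $C$ depend only on the dimension and on the exponents involved, while $C_0$ may also depend on the data. Sums over $\ell$ run over $\ell\in2^{\mathbb Z}$. We will often use that for $a,b>0$,
\begin{equation}\label{Dyadic}
\sum_\ell\min\left(A\ell^a,B\ell^{-b}\right)\leq CA^{\frac{b}{a+b}}B^{\frac{a}{a+b}}.
\end{equation}

We rely on the classical local theory \cite{BKM,KatoPonce}.

\begin{theorem}\label{LocalThm}
For $u^0\in H^s_{df}(\R^d)$, $s>1+\frac d2$, the Euler equation has a unique maximal solution $u\in C([0,T_{max});H^s_{df}(\R^d))$, and $\|u(\cdot,t)\|_{L^2}$ is constant. For axisymmetric, swirl-free data, $T_{max}<+\infty$ implies $\int_0^{T_{max}}\|\omega(\cdot,t)\|_{L^\infty}\diff t=+\infty$.
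\end{theorem}

The flow of such a solution preserves volume and leaves the axis invariant. By \eqref{Transport}, along any trajectory $(r(t),z(t))$ off the axis,
\begin{equation}\label{Cauchy}
\omega(r(t),z(t),t)=\left(\frac{r(t)}{r(0)}\right)^m\omega^0(r(0),z(0)).
\end{equation}
If $\omega^0$ has compact support, then the impulse $\int_{\R^d}r\omega\diff x=\int_{\R^d}r^{m+1}\xi\diff x$ is conserved. Indeed, its derivative is $(m+1)\int u_r\omega\diff x$, which vanishes after an integration by parts.

\section{Bounds on the velocity}

Throughout this section, $u\in L^2(\R^d)$ is divergence free, axisymmetric and swirl-free, and $\omega$ is bounded. We begin with the elementary gain that comes from the symmetry.

\begin{lemma}\label{PackLemma}
Let $f\geq0$ be a function on $\R^n\times\R$ that is invariant under rotations of $\R^n$. Let $x$ be a point at distance $r$ from the axis, and let $\mathcal T$ be the union of all rotations of the ball $B(x,\ell)$. Then
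\begin{equation}
\int_{B(x,\ell)}f\leq C\left(\frac{\ell}{r+\ell}\right)^{n-1}\int_{\mathcal T}f.
\end{equation}
\end{lemma}

\begin{proof}
The orbit of $x$ is an $(n-1)$-sphere of radius $r$, so $\mathcal T$ contains at least $C^{-1}(1+r/\ell)^{n-1}$ disjoint rotations of the ball.
\end{proof}

Next we localize the Biot--Savart law. Let $\varphi\geq0$ be smooth and radial, with unit integral and support in the unit ball, and let $\varphi_\delta=\delta^{-d}\varphi(\cdot/\delta)$. If $N$ is the fundamental solution of $-\Delta$, then $N_\delta=N-\varphi_\delta*N$ vanishes outside $B(0,\delta)$ by Newton's theorem. It satisfies $|\nabla^jN_\delta(x)|\leq C|x|^{2-d-j}$ for $j=1,2$, and $u=\varphi_\delta*u-N_\delta*\Delta u$. Since $\Delta(u_re_r)=\partial_z(\omega e_r)$ and $\Delta u_z=-\nabla\cdot(\omega e_r)$, we obtain
\begin{equation}\label{BS}
u_re_r=\varphi_\delta*(u_re_r)-\partial_zN_\delta*(\omega e_r),\qquad
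u_z=\varphi_\delta*u_z+\sum_{i<d}\partial_iN_\delta*\frac{\omega x_i}{r}.
\end{equation}

\begin{proposition}\label{NearProp}
Let $1\leq p<2$. Let $x$ be a point with coordinates $(r,z)$, where $0<r\leq1$, and let $x_0=(0,z)$. Set
\begin{equation}
W=\|\omega\|_{L^\infty(B(x_0,2r))},\qquad Y=r^{m-\frac dp}\|\xi\|_{L^p(B(x_0,2r))}.
\end{equation}
Then, with $C$ independent of $p$,
\begin{equation}\label{NearBound}
|u_z(x)|+\frac{|u_r(x)|}{r}\leq C\|u\|_{L^2}+C\int_{B(x_0,2)}\frac{|\xi(y)|}{|y-x_0|^2}\diff y+C_pW^{1-\frac p2}Y^{\frac p2}.
\end{equation}
\end{proposition}

\begin{proof}
Take $\delta=1$ in \eqref{BS}. By symmetry, both terms in the formula for $u_re_r$ vanish at $x_0$, so we may subtract their values there. The mollified terms then contribute at most $C\|u\|_{L^2}$ to \eqref{NearBound}.

For $|y-x_0|\geq2r$, the kernels $r^{-1}|\nabla N_1(x-y)-\nabla N_1(x_0-y)|$ and $|\nabla N_1(x-y)|$ are bounded by $C|y-x_0|^{-d}$, and they vanish if $|y-x_0|\geq2$. For $|y-x_0|\leq2r$, the kernel $r^{-1}|\nabla N_1(x_0-y)|$ obeys the same bound. Because $|\omega(y)|\leq|y-x_0|^{d-2}|\xi(y)|$, all of these contributions are controlled by the integral in \eqref{NearBound}.

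What remains is at most $CJ/r$, where
\begin{equation}
J=\int_{B(x_0,2r)}\frac{|\omega(y)|}{|x-y|^{d-1}}\diff y\leq C\sum_\ell\ell^{1-d}\int_{B(x,\ell)\cap B(x_0,2r)}|\omega|.
\end{equation}
The last integral is at most $C\ell^dW$. By H\"older's inequality and Lemma \ref{PackLemma}, applied to $|\omega|^p\mathbf 1_{B(x_0,2r)}$, it is also at most
\begin{equation}
C\ell^{d-\frac dp}\left(\frac\ell r\right)^{\frac mp}r^m\|\xi\|_{L^p(B(x_0,2r))}=C\ell^d\left(\frac r\ell\right)^{\frac2p}Y.
\end{equation}
Now \eqref{Dyadic} gives $J\leq C_prW^{1-\frac p2}Y^{\frac p2}$.
\end{proof}

If $q>d/m$, then $|y|^{-2}\in L^{q'}_{loc}(\R^d)$. H\"older's inequality therefore bounds the quantities in Proposition \ref{NearProp}, for $p\leq q$, by
\begin{equation}\label{Holder}
\int_{B(x_0,2)}\frac{|\xi(y)|}{|y-x_0|^2}\diff y\leq C\|\xi\|_{L^q(B(x_0,2))},\qquad
Y\leq Cr^{m-\frac dq}\|\xi\|_{L^q(B(x_0,2))}.
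\end{equation}
The exponent $m-\frac dq$ is positive.

\begin{proposition}\label{FarProp}
Suppose that $|\omega|\leq\lambda(1+r)^m$ everywhere, with $\lambda\geq1$. Then at all points with $r\geq2$,
\begin{align}
|u|&\leq C\left(1+\|u\|_{L^2}\right)\lambda^{\frac12}r^{\frac m4},\label{FarA}\\
|u|&\leq C\|u\|_{L^2}+C\lambda^{\frac12}\|r\omega\|_{L^1}^{\frac12}.\label{FarB}
\end{align}
\end{proposition}

\begin{proof}
For $\delta\leq1$, Lemma \ref{PackLemma} gives
\begin{equation}
|\varphi_\delta*u(x)|\leq C\delta^{-\frac d2}\|u\|_{L^2(B(x,\delta))}\leq C\delta^{-1}r^{-\frac m2}\|u\|_{L^2}.
\end{equation}
The other terms in \eqref{BS} are at most $C\delta\lambda r^m$. The choice $\delta=\lambda^{-1/2}r^{-3m/4}$ yields \eqref{FarA}.

For \eqref{FarB} take $\delta=1$. Using Lemma \ref{PackLemma} again, the terms involving $\omega$ are at most
\begin{equation}
C\sum_{\ell\leq1}\ell^{1-d}\int_{B(x,\ell)}|\omega|\leq C\sum_\ell\min\left(\ell\lambda r^m,\ \ell^{-1}r^{-m-1}\|r\omega\|_{L^1}\right),
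\end{equation}
and \eqref{Dyadic} completes the proof.
\end{proof}

\section{Global regularity and upper bounds}

In this section $u$ is a solution as in Theorem \ref{GeneralThm}, with $u^0\neq0$, and $M=\|\omega^0\|_{L^\infty}$. We first show that particles leave the axis at most exponentially fast, whatever happens far from it.

\begin{proposition}\label{StretchProp}
Every trajectory off the axis satisfies, for all $0\leq t<T_{max}$,
\begin{equation}\label{StretchBound}
\frac{r(t)}{r(0)}\leq C_0e^{CKt}(1+r(t)).
\end{equation}
\end{proposition}

\begin{proof}
Fix $T<T_{max}$ and a radius $0<\rho\leq1$, to be chosen below, and let
\begin{equation}
\Sigma(t)=\int_0^t\sup_{0<r\leq\rho,\ z\in\R}\frac{|u_r(r,z,t')|}{r}\diff t'.
\end{equation}
Along any trajectory, $\log\min(r(t),\rho)$ is Lipschitz, with derivative at most $\Sigma'(t)$. Hence $\min(r(t),\rho)\leq r(0)e^{\Sigma(t)}$, and so
\begin{equation}\label{Trunc}
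\frac{r(t)}{r(0)}\leq e^{\Sigma(t)}\max\left(1,\frac{r(t)}{\rho}\right).
\end{equation}
By \eqref{Cauchy}, it follows that $|\omega|\leq2^mMe^{m\Sigma(t)}$ wherever $r\leq2\rho$.

Let $\kappa=m-\frac dq>0$. Both norms in the definition of $K$ are conserved. Proposition \ref{NearProp} with $p=1$, together with \eqref{Holder}, therefore gives a constant $C_1=C_1(d,q)$ such that
\begin{equation}
\Sigma'(t)\leq C_1K+C_1\left(K\rho^\kappa Me^{m\Sigma(t)}\right)^{\frac12}.
\end{equation}
Now define $\rho$ by
\begin{equation}
\rho^\kappa=\min\left(1,\frac KM\right)e^{-3mC_1KT}.
\end{equation}
As long as $\Sigma\leq3C_1KT$, we have $\Sigma'\leq2C_1K$. By continuity, $\Sigma(T)\leq2C_1KT$. Substituting this and the value of $\rho$ into \eqref{Trunc} proves \eqref{StretchBound} at $t=T$, with constants independent of $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GeneralThm}]
The bound \eqref{LocalBound} follows from \eqref{Cauchy} and \eqref{StretchBound}.

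Along a trajectory, let $\hat r(t)=\max(2,r(t))$. If $r(0)\geq2$, then $r(t)/r(0)\leq\hat r(t)/\hat r(0)$. If $r(0)<2$, then $1+r(t)\leq3\hat r(t)/\hat r(0)$, and we use \eqref{StretchBound}. In both cases \eqref{Cauchy} gives
\begin{equation}\label{VortByRadius}
|\omega(r(t),z(t),t)|\leq C_0e^{CKt}\left(\frac{\hat r(t)}{\hat r(0)}\right)^m.
\end{equation}
By \eqref{LocalBound} and \eqref{FarA}, for almost every $t$,
\begin{equation}\label{RadiusODE}
|\hat r'(t)|\leq C_0e^{CKt}\hat r(t)^{\frac m4}.
\end{equation}

If $m<4$, integrating \eqref{RadiusODE} yields $\hat r(t)\leq C_0e^{CKt}\hat r(0)$. If $m=4$, it yields $\hat r(t)\leq\exp(C_0e^{CKt})\hat r(0)$. In the setting of (c), $\|r\omega\|_{L^1}$ is the conserved impulse, so \eqref{FarB} gives $|\hat r'|\leq C_0e^{CKt}$ in every dimension. In each case \eqref{VortByRadius} gives the stated bound on $[0,T_{max})$, and Theorem \ref{LocalThm} then shows that $T_{max}=+\infty$. This proves (a), (b) and (c).

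For (d), we have $m>4$ and $T_{max}<+\infty$. By \eqref{RadiusODE}, the functions $\hat r^{1-m/4}$ have a common Lipschitz constant $L$ on $[0,T_{max})$. So does their infimum over the trajectories in the support of $\omega$, which is $\max(2,R)^{1-m/4}$. By \eqref{LocalBound} and Theorem \ref{LocalThm}, $R$ is unbounded as $t\to T_{max}$. Hence $\max(2,R(t))^{1-m/4}\leq L(T_{max}-t)$, which is the claim because $m-4=d-6$.
\end{proof}

\section{Data satisfying the hypothesis}

Theorem \ref{UpperThm} follows from Theorem \ref{GeneralThm}(a) and the first two cases of the next proposition.

\begin{proposition}\label{HypProp}
Let $u^0\in H^s_{df}(\R^d)$ be axisymmetric and swirl-free. Then \eqref{Hyp} holds in each of the following cases:
\begin{enumerate}
\item[(i)] $d\in\{3,4\}$ and $s>1+\frac d2$;
\item[(ii)] $d=5$ and $s>4$;
\item[(iii)] $d\geq5$, $s>\frac{d+3}{2}-\frac2d$, and $\omega^0$ is compactly supported;
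\item[(iv)] $d\geq5$ and $u^0$ is in the Schwartz class.
\end{enumerate}
\end{proposition}

\begin{proof}
The vector field $f=\omega^0e_r$ belongs to $H^{s-1}(\R^d)$. It is bounded and continuous, and by symmetry it vanishes on the axis. The function $g(z)=\|f(\cdot,z)\|_{H^{s-1}(\R^{d-1})}$ belongs to $L^2(\R)$. The Sobolev embedding on horizontal slices gives, for almost every $z$,
\begin{equation}\label{Slice}
|\omega^0(r,z)|\leq Cg(z)r^\beta\qquad\text{whenever }\ 0<\beta\leq1\ \text{ and }\ \beta<s-\frac{d+1}{2}.
\end{equation}

In case (i) we can take $\beta>\frac12$, and then $\frac dm<q<\frac{2\beta+d-1}{m}$. Note that $q>2$. Thus $|\xi^0|^q\leq C\|\omega^0\|_{L^\infty}^{q-2}g(z)^2r^{2\beta-mq}$, which is integrable over $\{r\leq1\}\subset\R^d$. On $\{r\geq1\}$, $\xi^0$ is bounded.

In the other cases let $q_0=\frac{d-1}{m-\beta}$, so that $q_0\leq2$. By \eqref{Slice},
\begin{equation}
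\left|\left\{|\xi^0|>\tau\right\}\right|\leq C\tau^{-q_0}\int_\R g(z)^{q_0}\diff z.
\end{equation}
If $g\in L^{q_0}$, it follows that $\xi^0\in L^q+L^\infty$ for all $1\leq q<q_0$. Moreover, $q_0>\frac dm$ exactly when $\beta>1-\frac2d$. In case (ii) we take $\beta=1$, which gives $q_0=2$. In case (iii) some $\beta>1-\frac2d$ is allowed, and $g$ has compact support. In case (iv) we take $\beta=1$, and $g$ decays rapidly.
\end{proof}

\section{Travelling vortices with a stagnation point on the axis}

For the rest of the paper $d\in\{3,4,5\}$, and $k=\frac d2$.

Given $\xi$ on $\Pi$, regard $r^{m-1}\xi$ as an axisymmetric function on $\R^{d+1}\times\R$, and let $\phi_\xi$ be its Newtonian potential there. Thus
\begin{equation}
-\left(\partial_r^2+\frac dr\partial_r+\partial_z^2\right)\phi_\xi=r^{m-1}\xi,\qquad
\phi_\xi(r,z)=\int_\Pi G(r,\rb,z-\zb)\diff\nu_\xi(\rb,\zb),
\end{equation}
where $\diff\nu_\xi=r^{2m+1}\xi\diff r\diff z$ and
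\begin{equation}\label{Kernel}
G(r,\rb,z-\zb)=c_d\left\langle\left(r^2+\rb^2-2r\rb\tau+(z-\zb)^2\right)^{-k}\right\rangle.
\end{equation}
Here $c_d>0$, and $\langle\cdot\rangle$ is the average over $-1<\tau<1$ with weight $(1-\tau^2)^{m/2}$. Define
\begin{equation}
P(\xi)=\int_\Pi\diff\nu_{|\xi|},\qquad E(\xi)=\int_\Pi\phi_\xi\diff\nu_\xi.
\end{equation}
When $r^m\xi$ is bounded and compactly supported, a direct computation shows that the divergence free field in $L^2$ with vorticity $r^m\xi$ is
\begin{equation}\label{Velocity}
u_r=-r\partial_z\phi_\xi,\qquad u_z=r\partial_r\phi_\xi+(m+1)\phi_\xi,
\end{equation}
and that $\|u\|_{L^2}^2=|S^m|E(\xi)$. For $\xi\geq0$, the impulse equals $|S^m|P(\xi)$.

\begin{lemma}\label{PotentialLemma}
Let $\frac{d}{d-1}<q\leq+\infty$ and $\theta=\frac{d}{d-1+d/q'}\in(0,1)$. Then
\begin{equation}\label{PotentialBound}
\|\phi_\xi\|_{L^\infty}\leq C\|\xi\|_{L^q}^\theta P(\xi)^{1-\theta}.
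\end{equation}
If $|\xi|\leq1$ and $P(\xi)\leq1$, then also $|\phi_\xi(r,z)|\leq Cr^{-1/2}$.
\end{lemma}

\begin{proof}
Let $D_\ell$ be the disc in $\Pi$ of radius $\ell$ about $(r,z)$. The Newtonian kernel of $\R^{d+2}$ is homogeneous of degree $-d$, so Lemma \ref{PackLemma} with $n=d+1$ gives
\begin{equation}
|\phi_\xi(r,z)|\leq C\sum_\ell(r+\ell)^{-d}\nu_{|\xi|}(D_\ell).
\end{equation}
By H\"older's inequality,
\begin{equation}
\nu_{|\xi|}(D_\ell)\leq\min\left(P(\xi),\ C\|\xi\|_{L^q}(r+\ell)^{\frac d\theta}\left(\frac{\ell}{r+\ell}\right)^{\frac{2}{q'}}\right).
\end{equation}
For the terms with $\ell\geq r$ we use \eqref{Dyadic}. For those with $\ell<r$ we replace the minimum by the geometric mean with weights $1-\theta$ and $\theta$. This proves \eqref{PotentialBound}. For the last claim take $q=+\infty$ and equal weights. This bounds the sum by $C\sum_\ell\ell(r+\ell)^{-3/2}\leq Cr^{-1/2}$.
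\end{proof}

Let
\begin{equation}
\mathcal A=\{\xi:0\leq\xi\leq1,\ P(\xi)\leq1\},\qquad \mathcal E=\sup_{\mathcal A}E.
\end{equation}
By Lemma \ref{PotentialLemma}, $0<\mathcal E<+\infty$. Dilating $\xi$ by a factor $\lambda$ multiplies $P$ by $\lambda^{2d-1}$ and $E$ by $\lambda^{3d-2}$. Hence
\begin{equation}\label{Scaling}
E(\xi)\leq\mathcal EP(\xi)^\alpha\quad\text{for all }0\leq\xi\leq1,\qquad\text{where }\alpha=\frac{3d-2}{2d-1}>1.
\end{equation}
Set $U=\alpha\mathcal E/2$, and let $\mathcal M$ be the set of maximizers of $E$ in $\mathcal A$ that are even in $z$. The next proposition is a standard concentration-compactness argument, as in \cite{Lions,Choi}.

\begin{proposition}\label{CompactProp}
Let $\xi_n\in\mathcal A$ and $E(\xi_n)\to\mathcal E$. After passing to a subsequence and translating in $z$, we have $P(\xi_n-\xib)\to0$ for some $\xib\in\mathcal M$.

Every $\xib\in\mathcal M$ is the indicator function of the bounded set $\{\phib>U\}$, where $\phib=\phi_{\xib}$. The function $\phib$ is $C^1$ and even in $z$, tends to zero at infinity, and satisfies $\partial_z\phib<0$ for all $r\geq0$, $z>0$.
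\end{proposition}

\begin{proof}
The potentials of elements of $\mathcal A$ are bounded in $C^{1,1/2}_{loc}$ by elliptic regularity, and $G$ decays with the distance between its arguments. So weak-$*$ convergence in $\mathcal A$ implies convergence of the potentials in $C^1_{loc}$. Together with Lemma \ref{PotentialLemma}, this also shows that each such potential tends to zero at infinity.

\emph{Existence of a maximizer.} Since $\sup\phi_{\xi_n}\geq E(\xi_n)$, we can translate in $z$ so that $\phi_{\xi_n}(r_n,0)\geq\mathcal E/2$ for large $n$. The $r_n$ are bounded by Lemma \ref{PotentialLemma}. A subsequence therefore converges weak-$*$ to some nonzero $\xib\in\mathcal A$.

Split $\xi_n=\xi_n'+\xi_n''$ and $\xib=\xib'+\xib''$ into the parts inside and outside a ball of radius $R$. Then $\phi_{\xi_n'}\to\phi_{\xib'}$ uniformly, and the limit vanishes at infinity. Consequently
\begin{equation}
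E(\xi_n)-E(\xi_n'')=\int\phi_{\xi_n'}\diff\nu_{\xi_n'+2\xi_n''}\longrightarrow\int\phi_{\xib'}\diff\nu_{\xib'+2\xib''}\leq E(\xib).
\end{equation}
We apply \eqref{Scaling} to $\xi_n''$, and let $n\to\infty$ and then $R\to\infty$. The result is
\begin{equation}
\mathcal E\leq E(\xib)+\mathcal E\left(1-P(\xib)\right)^\alpha\leq\mathcal E\left(P(\xib)^\alpha+(1-P(\xib))^\alpha\right).
\end{equation}
Since $\alpha>1$ and $P(\xib)>0$, this forces $P(\xib)=1$ and $E(\xib)=\mathcal E$.

\emph{Structure of maximizers.} Let $\xib$ be any maximizer; by \eqref{Scaling}, $P(\xib)=1$. The kernel $G$ is strictly decreasing in $|z-\zb|$. For such a kernel, the Riesz rearrangement inequality is strict unless both functions are symmetric decreasing about the same point \cite[Theorem 3.9]{LiebLoss}. Applying this to almost every pair of slices $\xib(r,\cdot)$ and $\xib(\rb,\cdot)$, we find that after one translation in $z$, almost every slice is symmetric decreasing. Each slice is then a superposition of indicators of intervals $(-h,h)$. For $z>0$ we have $G(r,\rb,z+h)-G(r,\rb,z-h)<0$, and hence $\partial_z\phib<0$. In particular, the level sets of $\phib$ have measure zero.

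For $0\leq\xi\leq1$ with $P(\xi)<+\infty$, apply \eqref{Scaling} to $\xib+\epsilon(\xi-\xib)$ and differentiate at $\epsilon=0^+$. This gives $\int(\phib-U)\diff\nu_{\xi-\xib}\leq0$. Therefore $\xib=\mathbf 1_A$, where $A=\{\phib>U\}$, and $A$ is bounded.

\emph{Strong convergence.} For the sequence above,
\begin{equation}
P(\xi_n-\xib)=P(\xi_n)-P(\xib)+2\int_A\diff\nu_{1-\xi_n}\longrightarrow0.\qedhere
\end{equation}
\end{proof}

Let $\ub$ be the velocity of $\xib\in\mathcal M$, and let $V=(m+1)U$. If $\Psi=r^{m+1}(\phib-U)$, then \eqref{Velocity} gives $r^m\xib\,(\ub_r,\ub_z-V)=(-\partial_z\Psi_+,\partial_r\Psi_+)$. Hence, in the sense of distributions on $\R^d$,
\begin{equation}\label{Travel}
\nabla\cdot\left(\xib\,(\ub-Ve_z)\right)=0.
\end{equation}
In other words, the vortex travels along the axis with speed $V$. On the axis we have $\ub_z=(m+1)\phib$, so the following theorem says that the fluid at the centre moves faster than the vortex itself.

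\begin{theorem}\label{TouchThm}
If $d\in\{3,4,5\}$, then $\phib(0,0)>U$ for every $\xib\in\mathcal M$.
\end{theorem}

The proof rests on an explicit formula and an elementary inequality. We use the abbreviations
\begin{equation}
\begin{gathered}
a=r^2,\qquad b=\rb^2,\qquad w=(z-\zb)^2,\qquad S=a+b+w,\qquad D=S^2-4ab,\\
\sigma=\frac{S+\sqrt D}{2},\qquad \eta=\frac{ab}{\sigma^2},\qquad \gamma=\frac{3m+2}{4},\qquad f(\eta)=F\left(k-1,-\tfrac12;k+\tfrac12;\eta\right),
\end{gathered}
\end{equation}
where $F$ is the Gauss hypergeometric function. All Taylor coefficients of $f$ after the first are negative, so $f$ lies below each of its Taylor polynomials on $[0,1)$.

\begin{lemma}\label{FormulaLemma}
For $(r,z)\neq(\rb,\zb)$ with $r,\rb>0$,
\begin{equation}
G+\frac rk\partial_rG=c_d\,\frac{(b+w-a)f(\eta)}{\sigma^{k-1}D}.
\end{equation}
\end{lemma}

\begin{proof}
Let $y=4ab/S^2$. We expand \eqref{Kernel} in powers of $\tau$ and use $\langle\tau^{2j}\rangle=(\frac12)_j/(k+\frac12)_j$ to get
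\begin{equation}
r^kG=c_d(2\rb)^{-k}y^{\frac k2}F\left(\tfrac k2,\tfrac{k+1}{2};k+\tfrac12;y\right).
\end{equation}
We need three classical identities \cite[15.2.3, 15.3.3, 15.3.19]{AS}:
\begin{align}
\frac{\diff}{\diff y}\left(y^{a_1}F(a_1,a_2;a_3;y)\right)&=a_1y^{a_1-1}F(a_1+1,a_2;a_3;y),\\
F(a_1,a_2;a_3;y)&=(1-y)^{a_3-a_1-a_2}F(a_3-a_1,a_3-a_2;a_3;y),\\
F\left(a_1,a_1+\tfrac12;a_3;y\right)&=\left(\frac{2}{1+\sqrt{1-y}}\right)^{2a_1}F\left(2a_1,2a_1-a_3+1;a_3;\frac{1-\sqrt{1-y}}{1+\sqrt{1-y}}\right).
\end{align}
Since $r\partial_ry=2y(b+w-a)/S$ and $1-y=D/S^2$, the first two give
\begin{equation}
G+\frac rk\partial_rG=c_d\,\frac{b+w-a}{S^{k-1}D}\,F\left(\tfrac{k-1}{2},\tfrac k2;k+\tfrac12;y\right).
\end{equation}
By the third, the last factor equals $(S/\sigma)^{k-1}f(\eta)$.
\end{proof}

\begin{lemma}\label{InequalityLemma}
Let $m\in\{1,2,3\}$, $0<b<a$ and $w\geq0$, and set $Q=(a^\gamma-b^\gamma)(a-b)+w(a^\gamma+b^\gamma)$. Then
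\begin{equation}
\frac{Qf(\eta)}{\sigma^{k-1}D}<\left(1+\left(\frac ba\right)^{\frac m4}\right)\frac{a^\gamma}{(a+w)^k}.
\end{equation}
\end{lemma}

\begin{proof}
By homogeneity we may take $a=1$. Because $D=(1-b+w)^2+4bw$, we have $\sigma\geq1+w$. It is therefore enough to prove that $(1+w)Qf(\eta)<(1+b^{m/4})D$. Let $\mu=\frac{1-b^\gamma}{1-b}$, so that
\begin{equation}
Q=(1-b)^2\mu+w(1+b^\gamma),\qquad D=\left[(1-b)^2+w(1+2b)\right]+w(1+w).
\end{equation}
The second term of $Q$ is controlled by the last term of $D$, since $f\leq1$ and $\gamma\geq\frac m4$. Also $\frac{1+2b}{(1-b)^2}\geq\frac{1}{1-b}$. So it suffices to show that
\begin{equation}\label{Reduced}
(1+w)\mu f(\eta)<\left(1+b^{\frac m4}\right)\left(1+\frac{w}{1-b}\right).
\end{equation}
If $m\leq2$, then $\gamma\leq2$, so $\mu\leq1+b<1+b^{m/4}$, and \eqref{Reduced} follows.

Now let $m=3$, so that $\gamma=\frac{11}{4}$ and
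\begin{equation}
f(\eta)\leq\tilde f(\eta):=1-\frac\eta4-\frac{5\eta^2}{128}.
\end{equation}
From $\sigma^2-S\sigma+b=0$ we get $w=(\sigma-1)(1-b/\sigma)\geq(\sigma-1)(1-b)$. Together with $\sigma\geq1+w$, this gives
\begin{equation}
0\leq b-\eta=b\left(1-\frac{1}{\sigma^2}\right)\leq2b\,\frac{\sigma-1}{\sigma}\leq\frac{2b}{1-b}\cdot\frac{w}{1+w}.
\end{equation}
On $[0,1]$ we have $|\tilde f'|\leq\frac13$ and $\tilde f\geq\frac23$. Thus
\begin{equation}
(1+w)\tilde f(\eta)\leq(1+w)\tilde f(b)\left(1+\frac{b-\eta}{2}\right)\leq\tilde f(b)\left(1+\frac{w}{1-b}\right),
\end{equation}
and it remains to prove that $\mu\tilde f(b)<1+b^{3/4}$.

The mean value theorem gives $\mu=1+b+b^2\frac{1-b^{3/4}}{1-b}\leq1+b+\frac34b^{7/4}$. We multiply by $\tilde f(b)$, discard the negative term in $b^{15/4}$, and use $b^{11/4}\geq b^3$. This leaves
\begin{equation}
\mu\tilde f(b)\leq1+b^{\frac34}g(b),\qquad g(b)=\frac34b^{\frac14}+\frac34b-\frac{37}{128}b^{\frac54}-\frac{29}{128}b^{\frac94}.
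\end{equation}
The function $g$ is concave and $g'(1)=\frac{17}{256}>0$, so $g(b)\leq g(1)=\frac{63}{64}<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TouchThm}]
Let $A=\{\phib>U\}$, which has the form $\{|z|<h(r)\}$. The function $r^k(\phib-U)_+$ is Lipschitz, is compactly supported, and vanishes at $r=0$. Integrating its $r$-derivative over $\Pi$, we find that
\begin{equation}\label{Balance}
U\int_Ar^{k-1}\diff r\diff z=\int_Ar^{k-1}\left(\phib+\frac rk\partial_r\phib\right)\diff r\diff z=:I.
\end{equation}
We will compare $I$ with
\begin{equation}\label{AxisAverage}
I_0:=\int_Ar^{k-1}\phib(0,z)\diff r\diff z\leq\phib(0,0)\int_Ar^{k-1}\diff r\diff z.
\end{equation}

Note that $\rb^{2m+1}=\rb^{k-1}b^\gamma$. We insert the kernel, using Lemma \ref{FormulaLemma}, and symmetrize in the two points. The double integrals converge absolutely, and we obtain
\begin{align}
I&=c_d\iint_{A\times A,\ \rb<r}(r\rb)^{k-1}\frac{Qf(\eta)}{\sigma^{k-1}D},\\
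I_0&=c_d\iint_{A\times A,\ \rb<r}(r\rb)^{k-1}\left(\frac{a^\gamma}{(a+w)^k}+\frac{b^\gamma}{(b+w)^k}\right).
\end{align}

Fix $\rb<r$. Integrating a function of $v=z-\zb$ over the two slices of $A$ amounts to integrating it in $v$ against
\begin{equation}
\varpi=\mathbf 1_{(-h(r),h(r))}*\mathbf 1_{(-h(\rb),h(\rb))},
\end{equation}
which is even and nonincreasing in $|v|$. Rescaling $v$, and using $\gamma+\frac12-k=\frac m4$, we get
\begin{equation}
\int_\R\frac{b^\gamma\varpi(v)}{(b+v^2)^k}\diff v
=\left(\frac ba\right)^{\frac m4}\int_\R\frac{a^\gamma\varpi\big(\sqrt{b/a}\,v\big)}{(a+v^2)^k}\diff v
\geq\left(\frac ba\right)^{\frac m4}\int_\R\frac{a^\gamma\varpi(v)}{(a+v^2)^k}\diff v.
\end{equation}
Lemma \ref{InequalityLemma} now shows that $I<I_0$. By \eqref{Balance} and \eqref{AxisAverage}, $U<\phib(0,0)$.
\end{proof}

\section{Exponential growth}

In this section we prove Theorem \ref{LowerThm}. We first need a way to locate a vortex along the axis.

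Let $\chi(r)=r^{m+1}/(1+r^{m+1})$. For nonzero $\xi\in\mathcal A$, define the centre $\zeta(\xi)$ as the unique root $\zeta$ of the strictly decreasing function
\begin{equation}\label{Centre}
\zeta\longmapsto\int_{\R^d}\xi\,\chi(r)\tanh(z-\zeta)\diff x.
\end{equation}
Since $\chi\leq r^{m+1}$, the centre is continuous with respect to the norm $P$. It commutes with translations in $z$, and it vanishes on $\mathcal M$. Consequently, in Proposition \ref{CompactProp} we may take the translations to be those that put the centre of each $\xi_n$ at $0$. In particular, $\mathcal M$ is compact with respect to $P$.

\begin{lemma}\label{BoxLemma}
There exist $0<z_1<z_2$, $0<\rho_0\leq1$ and $c>0$ such that for all $\xib\in\mathcal M$ and $0<r\leq\rho_0$,
\begin{equation}
\ub_z(r,z_1)\geq V+3c,\qquad \ub_z(r,z_2)\leq V-3c,\qquad \ub_r(r,z)\geq3cr\ \text{ for }z_1\leq z\leq z_2.
\end{equation}
\end{lemma}

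\begin{proof}
The map $\xib\mapsto\phib$ is continuous from the compact set $\mathcal M$ into $C^1_{loc}$. By Theorem \ref{TouchThm}, there is $z_1>0$ with $\phib(0,z_1)>U$ for all $\xib\in\mathcal M$. Since $\phib(0,z)$ decreases to zero as $z\to+\infty$, compactness gives $z_2>z_1$ with $\phib(0,z_2)<U$ for all $\xib\in\mathcal M$. Finally, $-\partial_z\phib(0,z)>0$ on $[z_1,z_2]$. The lemma follows from \eqref{Velocity} and compactness.
\end{proof}

We now define the data. Let $\beta=1$ if $d=4$ or $d=5$, and fix $s-2<\beta<1$ if $d=3$. In all cases $\beta<m$, and $q_0=\frac{d-1}{m-\beta}$ satisfies $q_0\geq2$ and $q_0>\frac dm$. Fix $\frac dm<q<q_0$.

Choose $\xi^*\in\mathcal M$. It is the indicator function of an open set, so there are nonzero functions $\xi_{1,j}^0\in C_c^\infty(\{r>0\})$, even in $z$, with $0\leq\xi^0_{1,j}\leq\xi^*$ and $\xi^0_{1,j}\to\xi^*$ almost everywhere. Let $\psi\in C_c^\infty(\R^d)$ be axisymmetric and nonnegative, with $\psi=1$ on $\{r\leq1,\ z_1\leq z\leq z_2\}$. Set
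\begin{equation}
\xi_j^0=\xi_{1,j}^0+\xi_{2,j}^0,\qquad \xi_{2,j}^0=\epsilon_jr^{\beta-m}\psi.
\end{equation}
Here $\epsilon_j>0$ tends to zero and is small enough that $P(\xi_j^0)\leq1$, which is possible because $P(\xi_{1,j}^0)<1$.

The vector field $\omega_j^0e_r=(r^{m-1}\xi_{1,j}^0+\epsilon_jr^{\beta-1}\psi)(x',0)$ has compact support. It is smooth if $\beta=1$. If $d=3$, it belongs to $H^{s-1}$, because $s-1<\beta+1$. So the velocity $u_j^0$ has the regularity required in Theorem \ref{LowerThm}. Moreover, $\xi_j^0\in L^{\tilde q}$ for all $1\leq\tilde q<q_0$. By Theorem \ref{GeneralThm}(a), the solution $u_j$ is global.

Let $\xi_{1,j}(t)$ and $\xi_{2,j}(t)$ be the two parts of $\xi_j^0$, transported by $u_j$, and let $\zeta_j(t)=\zeta(\xi_{1,j}(t))$. Note that $\zeta_j(0)=0$. For a velocity field $v$ with relative vorticity $\xi_v$, write
\begin{equation}
\mathcal D(v)=\|v\|_{L^2}+\sup_{x_0\text{ on the axis}}\|\xi_v\|_{L^q(B(x_0,2))}.
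\end{equation}

\begin{proposition}\label{StabilityProp}
The functions $\zeta_j$ are $C^1$, and as $j\to\infty$,
\begin{equation}
\sup_{t\geq0}\left(|\zeta_j'(t)-V|+\inf_{\xib\in\mathcal M}\mathcal D\big(u_j(\cdot+\zeta_j(t)e_z,t)-\ub\big)\right)\longrightarrow0.
\end{equation}
\end{proposition}

\begin{proof}
Both parts are nonnegative and the total impulse is conserved. Hence $P(\xi_j(t))\leq1$ and $\xi_{1,j}(t)\in\mathcal A$. The norm $\|\xi_{2,j}(t)\|_{L^q}$ is constant in time and tends to zero as $j\to\infty$. By Lemma \ref{PotentialLemma}, $\|\phi_{\xi_{2,j}(t)}\|_{L^\infty}$ and $E(\xi_{2,j}(t))$ tend to zero uniformly in $t$. Conservation of energy then gives, uniformly in $t$,
\begin{equation}
E(\xi_{1,j}(t))\geq E(\xi_j(t))-2\|\phi_{\xi_{2,j}(t)}\|_{L^\infty}\geq E(\xi_{1,j}^0)-o(1)\longrightarrow\mathcal E.
\end{equation}

Let $t_j\geq0$ be arbitrary. It suffices to prove convergence at the times $t_j$ along a subsequence of any given subsequence. We evaluate everything at $t_j$ and translate so that $\zeta_j(t_j)=0$. By Proposition \ref{CompactProp}, we may assume that $P(\xi_{1,j}-\xib)\to0$ for some $\xib\in\mathcal M$.

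Lemma \ref{PotentialLemma} with exponent $+\infty$ gives $E(\xi_{1,j}-\xib)\to0$, and so $\|u_j-\ub\|_{L^2}\to0$. Since $|\xi_{1,j}-\xib|\leq1$, for all $\delta>0$ and all $x_0$ on the axis we have
\begin{equation}
\int_{B(x_0,2)}|\xi_{1,j}-\xib|^q\diff x\leq C\delta^{d-1}+C\delta^{-(m+1)}P(\xi_{1,j}-\xib).
\end{equation}
Therefore $\mathcal D(u_j-\ub)\to0$.

Next let $H=\chi(r)\tanh z$. The implicit function theorem, applied to \eqref{Centre}, shows that $\zeta_j$ is $C^1$ and that
\begin{equation}
\zeta_j'(t_j)=\frac{\int\xi_{1,j}\,u_j\cdot\nabla H\diff x}{\int\xi_{1,j}\,\partial_zH\diff x}.
\end{equation}
We have $|\nabla H|^2+|\partial_zH|\leq Cr^{m+1}$. Thus $\xi_{1,j}\nabla H\to\xib\nabla H$ in $L^2$, and both integrals converge to the corresponding ones for $\xib$ and $\ub$. The limit of the denominator is positive, and by \eqref{Travel} the quotient of the limits is $V$.
\end{proof}

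\begin{proof}[Proof of Theorem \ref{LowerThm}]
Fix $j$ large and drop it from the notation, writing $\epsilon_0$ for $\epsilon_j$. By Proposition \ref{StabilityProp}, we may assume that $|\zeta'(t)-V|\leq c$ for all $t$. By the same proposition and \eqref{Holder}, we may also assume that for each $t$ there is $\xib\in\mathcal M$ such that, for
\begin{equation}
v=u(\cdot+\zeta(t)e_z,t)-\ub,
\end{equation}
the first two terms on the right of \eqref{NearBound} add up to at most $c/2$.

\emph{The remaining term of \eqref{NearBound}.} By Theorem \ref{GeneralThm}(a), for $v$ we have $W\leq C_0e^{C_0t}$, with $C_0$ independent of $p$. Let $\kappa=m-\frac dq>0$. For $1\leq p<2$ we have $\max(p,q)<q_0$, so \eqref{Holder} with the exponent $\max(p,q)$ gives $Y\leq C_{0,p}r^\kappa$. Here $C_{0,p}$ depends on the data and on $p$, but not on $t$. Hence for $0<r\leq1$,
\begin{equation}\label{ErrorBound}
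|v_z|+\frac{|v_r|}{r}\leq\frac c2+C_{0,p}\,e^{C_0(1-\frac p2)t}\,r^{\frac\kappa2}.
\end{equation}
Let $\epsilon=c(m-\beta)>0$, and fix $p$ so close to $2$ that $C_0(1-\frac p2)<\frac{\epsilon\kappa}{2}$. Given $T>0$, set $\rho=e^{-\epsilon T}$. For all sufficiently large $T$ we have $\rho\leq\rho_0$, and the right side of \eqref{ErrorBound} is at most $c$ whenever $t\leq T$ and $r\leq\rho$. For these $t$ and $r$, Lemma \ref{BoxLemma} gives
\begin{gather}
u_z(r,\zeta(t)+z_1,t)\geq\zeta'(t)+c,\qquad u_z(r,\zeta(t)+z_2,t)\leq\zeta'(t)-c,\label{Trap}\\
u_r(r,z,t)\geq2cr\qquad\text{for }z_1\leq z-\zeta(t)\leq z_2.\label{Lift}
\end{gather}

\emph{Choice of a particle.} Consider the trajectory starting at $(r_0,z_*)$, where $z_*=\frac12(z_1+z_2)$. The quantity $\max_{0\leq t\leq T}r(t)$ is continuous in $r_0$. It vanishes for $r_0=0$, and it is at least $\rho$ for $r_0=\rho$. Choose $0<r_0\leq\rho$ for which it equals $\rho$.

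This particle stays in $\{r\leq\rho\}$ up to time $T$. By \eqref{Trap}, it therefore stays in the slab $z_1<z-\zeta(t)<z_2$. By \eqref{Lift}, $r(t)$ is increasing, so that
\begin{equation}
\rho=r(T)\geq r_0e^{2cT}.
\end{equation}
Since $\omega^0(r_0,z_*)\geq\epsilon_0r_0^\beta$ and $\beta\leq1$, we conclude from \eqref{Cauchy} that
\begin{equation}
\|\omega(\cdot,T)\|_{L^\infty}\geq\epsilon_0r_0^\beta\left(\frac{\rho}{r_0}\right)^m=\epsilon_0\rho^\beta\left(\frac{\rho}{r_0}\right)^{m-\beta}\geq\epsilon_0e^{-\epsilon T}e^{2\epsilon T}=\epsilon_0e^{\epsilon T}.
\end{equation}
This holds for all sufficiently large $T$. The function $t\mapsto\|\omega(\cdot,t)\|_{L^\infty}$ is continuous and positive, so the theorem follows with a suitably small $c_0$.
\end{proof}

\end{document}
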